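# K-theory of non-unitary representations of discrete groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every countable group $G$ has a dual Dirac element, provided that $G$ is allowed to act on Hilbert modules with exponential growth. In particular, every K-theory class on the classifying space of a countable torsion-free group comes from a Fredholm representation by bounded invertible operators. We also show that the assembly map identifies $K^G_*(\underline EG)$ with the inverse limit of the K-groups of the universal C\*-algebras for representations of exponential growth. No geometric or finiteness assumption on $G$ is needed. For unitary representations, both the existence of dual Dirac elements and the bijectivity of the assembly map fail in general.

## 1. Introduction

Mishchenko introduced Fredholm representations in his work on the Novikov conjecture [Mi]. Such a representation of a group $G$ consists of two unitary representations and a Fredholm operator that intertwines them modulo compact operators. It determines a class in the K-theory of $BG$, and the basic problem is to realize all classes in this way. With coefficients, this becomes Kasparov's problem of constructing a dual Dirac element [Ka]. The Baum–Connes conjecture asks for a description of the dual theory, the K-homology of the classifying space, by a C\*-algebra built from representations of $G$. Recent counterexamples show that neither the dual Dirac element nor the Baum–Connes isomorphism is available for all groups [O1, O2].

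In this paper we solve both problems for all countable groups after dropping unitarity. The representations remain representations on Hilbert spaces, and their growth is at most exponential.

Throughout, $G$ is countable and $|\cdot|$ is an integer-valued length function, positive away from $1$, with
$$\sum_{g\ne1}e^{-|g|}\le1.$$
For example, give the $j$-th element of a generating set the weight $j+1$. We write $Z$ for a second countable locally compact model of $\underline EG$. Coefficient algebras are separable, and crossed products are maximal.

### 1.A. Fredholm representations

Let $B$ be a $G$-C\*-algebra and $\mathcal E$ a countably generated graded Hilbert $B$-module. We call a $G$-action on $\mathcal E$ in Kasparov's sense *unitary*. An action is *bounded* if each group element differs from its image in a fixed unitary action by an even invertible adjointable operator. A *Fredholm representation over $B$* is a module with a bounded action and an odd operator $D$ that is invertible and $G$-invariant modulo compact operators. It has a class in
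$$K^0_G(Z;B):=RKK^G(Z;\mathbb C,B),$$
see Subsection 2.A.

**Theorem 1.1.** *For every countable group $G$ and every $G$-C\*-algebra $B$, each element of $K^0_G(Z;B)$ is the class of a Fredholm representation over $B$ with $\|g\|\le e^{15|g|}$.*

A dual Dirac element is a unitary Fredholm representation realizing one particular class, the inverse over $Z$ of the Dirac morphism [MN, §8]. Thus Theorem 1.1 provides a dual Dirac element of exponential growth.

For torsion-free $G$, the group $K^0_G(Z;\mathbb C)$ is the representable K-theory of $BG$. An operator of index zero has an invertible compact perturbation, so we obtain the following.

**Corollary 1.2.** *Let $G$ be torsion-free. Every class in $\widetilde K^0(BG)$ is the difference class of the flat Hilbert bundles given by two homomorphisms $\pi_\pm\colon G\to GL(\ell^2)$ for which all $\pi_+(g)-\pi_-(g)$ are compact.*

### 1.B. The assembly map

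For $n\ge0$ let $C^*_n=C_n^*(G)$ be the universal unital C\*-algebra generated by a homomorphism $\tau_n$ from $G$ to its invertible elements with $\|\tau_n(g)\|\le e^{n|g|}$. These algebras form a tower of surjections ending in the maximal group C\*-algebra $C^*_0$. If $G$ is finitely generated, every representation of $G$ by bounded operators on a Hilbert space factors through some $C^*_n$.

Let $\mathsf P$ be the source of the Dirac morphism, so that $K_*(\mathsf P\rtimes G)=K^G_*(Z)$. The flat bundle of $\tau_n$ defines an assembly morphism
$$\mu_n\in KK(\mathsf P\rtimes G,C^*_n),$$
see Subsection 2.C. These morphisms are compatible with the tower, and $\mu_0$ induces the maximal assembly map.

**Theorem 1.3.** *For every countable group $G$ there is $n_0$ with the following properties.*

*(a) For $n\ge n_0$ the morphism $\mu_n$ is split injective in KK-theory.*

*(b) For $n\ge0$ the surjection $C^*_{n+n_0}\to C^*_n$ factors through $\mu_n$ in E-theory.*

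Hence the tower of K-groups is pro-isomorphic to a constant tower.

**Corollary 1.4.** *For every countable group the assembly map*
$$K^G_*(\underline EG)\longrightarrow\varprojlim_nK_*(C^*_n(G))$$
*is an isomorphism. An element of $K_*(C^*_{\max}(G))$ lies in the image of the maximal assembly map if and only if it lifts to $K_*(C^*_{n_0}(G))$.*

### 1.C. Comparison with the unitary case

Unitary dual Dirac elements were constructed by Kasparov for groups acting properly on Hadamard manifolds [Ka], by Kasparov and Skandalis for suitable actions on bolic spaces [KS], and by Tu for groups that embed coarsely in Hilbert space [Tu]. Such an element makes the reduced assembly map injective. Therefore the unitary version of Theorem 1.1 is false for the group of [O1]. In Corollary 1.4 the tower cannot be replaced by $C^*_0$, because of the Kazhdan projections of infinite groups with property (T).

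Cycles of exponential growth were introduced into this subject by Lafforgue [La1], who used them on Hilbert spaces for hyperbolic groups [La2]. These constructions depend on the geometry of the group. Baum, Guentner and Willett proposed to correct the Baum–Connes conjecture by completions between the reduced and the maximal one [BGW]. The algebras $C^*_n$ lie beyond the maximal one.

We do not decide whether Corollary 1.2 holds with unitary representations, or whether $\mu_0$ is always injective.

### 1.D. Overview

Section 2 collects the results that we quote. Section 3 deduces the main theorems from a transfer theorem. The transfer turns a family of Fredholm operators on the sphere of $\ell^2(G)$ into a single Fredholm representation.

The transfer is constructed in Section 5 by tensoring with the de Rham complex of a contractible space $Y$ of step functions. Combining such a tensor product with a map that varies slowly along a contraction is familiar from proofs of the Farrell–Jones conjecture, see for instance [BL].

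The required estimate compares two rates. At a step function of total length $L$, the contraction of Section 4 has rate proportional to $L$. The map from $Y$ to the sphere constructed in Section 6 has a derivative of trace norm $o(L)$. The only property of $G$ used for this is that there are at most exponentially many paths of length $L$.

## 2. Preliminaries

We write $x\cdot y$ for the Kasparov product "first $x$, then $y$". Commutators are graded. The symbol $\lesssim$ denotes an inequality up to an absolute constant. Put $V=\ell^2(G,\mathbb R)$, and let $\mathbb S\subset V$ be the set of non-negative unit vectors. A cutoff function $\chi$ on $Z$, with $\sum_g\chi(g^{-1}z)=1$, gives an equivariant map
$$\zeta\colon Z\to\mathbb S,\qquad \zeta(z)(g)=\chi(g^{-1}z)^{1/2}.$$

### 2.A. Families over $Z$

Let $\mathcal E$ carry a bounded action. Let $z\mapsto D_z$ be a norm-continuous family of odd operators, invertible modulo compact operators, with $gD_zg^{-1}-D_{gz}$ compact. Average the inner product and the operator with the weights $\chi(g^{-1}z)$. This gives a unitary $G$-Hilbert $C_0(Z,B)$-module and an equivariant field of Fredholm operators from its even to its odd part, hence a class in $K^0_G(Z;B)$.

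The class is additive and natural in $B$. It is invariant under norm-continuous deformations of the family and of the action. It vanishes if the family is equivariant and invertible. The class of a Fredholm representation is that of the constant family.

### 2.B. Descent

Let $(\mathcal E,D)$ be a Fredholm representation of exponential growth, and let $T\colon\mathcal E^+\to\mathcal E^-$ be the component of $D$. Modify the inner product on $\mathcal E^+$ by a positive invertible compact perturbation of $T^*T$. Then $T$ is unitary modulo compact operators, and $\|g\|\le e^{n|g|}$ for some $n$.

The formula $x\otimes b\mapsto gx\otimes gb$ defines a representation of $C^*_n$ on $\mathcal E\otimes_B(B\rtimes G)$. Being essentially unitary, $T\otimes1$ intertwines the adjoints of the group elements as well, modulo compact operators. We obtain
$$j(\mathcal E,D)\in\varinjlim_nKK(C^*_n,B\rtimes G).$$
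This is natural in $B$ and invariant under deformations with a common exponential bound. For unitary cycles it is Kasparov's descent.

Suppose $G$ acts trivially on $B$, and let $\nu\in KK(C_n^*,B)$ be the composite of $j(\mathcal E,D)$ with $B\rtimes G\to B$. By construction, the class of $(\mathcal E,D)$ is $[\tau_n]\cdot\nu$. Here $[\tau_n]\in K^0_G(Z;C^*_n)$ is the class of the module $C^*_n$ with action $\tau_n$ and operator $0$.

### 2.C. The Dirac morphism

Let $p^*\colon KK^G(A,B)\to RKK^G(Z;A,B)$ be inflation. By Meyer and Nest [MN, §§5, 7] there are $\mathsf P$ and $\mathsf D\in KK^G(\mathsf P,\mathbb C)$ with the following properties.

* **(D1)** The map $p^*$ is bijective if $A$ is proper or $A=\mathsf P$.
* **(D2)** The element $p^*\mathsf D$ is invertible, and $\mathsf D$ induces the assembly map.
* **(D3)** An element of the ring $K^0_G(Z;\mathbb C)$ is invertible if its restriction to $R(F)$ is invertible for every finite subgroup $F$.

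For a trivial action on $B$ we identify $KK^G(A,B)$ with $KK(A\rtimes G,B)$. We define $\mu_n$ by $p^*\mu_n=p^*\mathsf D\cdot[\tau_n]$.

### 2.D. The C\*-algebra of a Hilbert space

Let $S=C_0(\mathbb R)$. Let $\mathcal A$ be the separable nuclear $G$-C\*-algebra associated with $V$ by Higson, Kasparov and Trout, with its grading forgotten. We use the following results from [HKT, HK], see also [Ni, §7]. They hold for all linear isometric actions.

* **(H1)** There are an invariant unbounded self-adjoint multiplier $\mathsf C$ of $\mathcal A$ and an equivariant linear isometry $\operatorname{cl}$ from $V$ to the self-adjoint multipliers, such that $\beta_\xi(f)=f(\mathsf C-\operatorname{cl}\xi)$ defines homomorphisms $\beta_\xi\colon S\to\mathcal A$.
* **(H2)** Give $\Omega=V\times[0,\infty)$ the weakest topology for which the coordinates of $h$ and $\|h\|^2+r^2$ are continuous functions of $(h,r)$. Then $\Omega$ is locally compact, and $C_0(\Omega)$ embeds equivariantly and non-degenerately in the center of $\mathcal A$. For even $f$, the element $\beta_\xi(f)$ is the function $f(\sqrt{\|h-\xi\|^2+r^2})$.
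* **(H3)** The equivariant homomorphism $\beta_0$ is split injective in $E^G$.

We also use descent in equivariant E-theory [GHT], and the equality $E^G(A,\mathbb C)=KK^G(A,\mathbb C)$ for proper nuclear $A$ [KS, Appendix].

## 3. Formal framework of the proofs

### 3.A. The transfer

**Definition 3.1.** Let $\mathcal E$ be a graded Hilbert $B$-module with a unitary action. A *tame map* is an equivariant norm-smooth map $c$ from $\{\xi\in V:\|\xi\|>1/2\}$ to the odd self-adjoint operators on $\mathcal E$, such that $c$ and each of its derivatives are bounded and all $c(\xi)^2-1$ are compact.

**Theorem 3.2 (Transfer).** *For every tame map $c$ over $B$ there is a Fredholm representation $\operatorname{tr}(c)$ over $B$ with $\|g\|\le e^{15|g|}$ and the following properties.*

*(a) Its class in $K^0_G(Z;B)$ is that of the family $c\circ\zeta$.*

*(b) If $\phi\colon B\to B'$ is an equivariant surjection and $\phi_*c$ is constant with value $c_0$, then $j(\phi_*\operatorname{tr}(c))=j(c_0)$.*

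The proof occupies Sections 4 to 6.

### 3.B. The Bott family

**Lemma 3.3.** *The set $U=\{(h,r)\in\Omega:\|h\|>r\}$ is open, and $G$ acts properly on it.*

*Proof.* The set $U$ is the directed union of the open sets
$$U_F=\{2\|h|_F\|^2>\|h\|^2+r^2\},\qquad F\subset G\text{ finite}.$$
Every compact subset lies in some $U_F$. If $(h,r)$ and $(gh,r)$ both lie in $U_F$, then $F$ and $g^{-1}F$ each carry more than half of $\|h\|^2$. Thus $g\in FF^{-1}$. ∎

Consequently $A=S\otimes C_0(U)\mathcal A$ is a proper nuclear ideal of $S\otimes\mathcal A$. Choose a Bott projection $b\in M_2((S\otimes S)^+)$, with scalar part $b_\infty$, such that $b-b_\infty$ is smooth and compactly supported in $\mathbb R\times(-\frac14,\frac14)$. Put $b_\xi=(1\otimes\beta_\xi)(b)$.

By (H1), Fourier inversion and the Dyson expansion, $\xi\mapsto b_\xi$ is equivariant and smooth with bounded derivatives. If $\|\xi\|>1/2$ and $\|h-\xi\|^2+r^2<1/16$, then $\|h\|>1/4>r$. So (H2) gives $b_\xi\in M_2(A^+)$ for $\|\xi\|>1/2$. We obtain
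$$\mathbf b=[b_\zeta]-[b_\infty]\in K^0_G(Z;A).$$

By (H3) there is an element of $E^G(S\otimes\mathcal A,\mathbb C)$ that sends $[b_0]-[b_\infty]$ to $1$. Let $\alpha\in KK^G(A,\mathbb C)$ be its restriction.

**Proposition 3.4.** *Every class in $K^0_G(Z;B)$ is represented by $c\circ\zeta$ for a tame map $c$.*

*Proof.* If a finite subgroup fixes $z\in Z$, it fixes the segment from $\zeta(z)$ to $0$. Hence $u=\mathbf b\cdot p^*\alpha$ restricts to $1$ on every finite subgroup, and it is invertible by (D3). Given $y\in K^0_G(Z;B)$, use (D1) to choose $x\in KK^G(A,B)$ with $p^*x=p^*\alpha\cdot u^{-1}\cdot y$. Then $y=\mathbf b\cdot p^*x$.

Since $A$ is proper, averaging with a cutoff function makes the operator in a cycle for $x$ invariant. The usual doubling makes it an involution. Thus $x$ is given by equivariant homomorphisms $\phi_\pm\colon A\to\mathcal L(\mathcal E_0)$ with compact difference. Extend them unitally and put $p_\pm=\phi_\pm(b_\xi)$.

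Let $\mathsf s$ be the unilateral shift. On $\ell^2(\mathbb N)\otimes\mathcal E_0^2$ define
$$W_\pm=\mathsf s\otimes p_\pm+1\otimes(1-p_\pm),\qquad T=W_+^*W_-,\qquad c(\xi)=\begin{pmatrix}0&T^*\\T&0\end{pmatrix}.\tag{3.5}$$
The $W_\pm$ are isometries whose range projections differ by a compact operator, so $c$ is tame. The operator $T$ is unitarily equivalent to the sum of an identity and
$$1-p_+\colon\operatorname{im}(1-p_-)\longrightarrow\operatorname{im}(1-p_+).$$
This is the standard cycle for $(-\mathbf b)\cdot p^*(-x)=y$. ∎

*Proof of Theorem 1.1 modulo Theorem 3.2.* Apply Theorem 3.2(a) to the map from Proposition 3.4. ∎

### 3.C. The tower

*Proof of Theorem 1.3 modulo Theorem 3.2.* (a) Let $B=\mathsf P\rtimes G$ with the trivial action. By (D1) and (D2) we have $K^0_G(Z;B)\cong KK(B,B)$. Realize the identity by a Fredholm representation as in Theorem 1.1. Subsection 2.B gives $\nu\in KK(C^*_n,B)$, for large $n$, with $\mu_n\cdot\nu=1$.

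(b) We first factor the trivial representation $\varepsilon$ through $A\rtimes G$. Let
$$B=\{f\in C([0,1],S\otimes\mathcal A):f(1)\in A\}.$$
Formula (3.5), with $p_+=(\theta\mapsto b_{\theta\xi})$ and $p_-=b_\infty$, defines a tame map $c$ over $B$. Let $\eta$ be the evaluation of $\operatorname{tr}(c)$ at $\theta=1$. It is a Fredholm representation over $A$.

At $\theta=0$ the map $c$ is constant and represents $[b_0]-[b_\infty]$. The two evaluations $B\to S\otimes\mathcal A$ are homotopic. Theorem 3.2(b) and the definition of $\alpha$ therefore give, for large $n_0$,
$$j(\eta)\cdot\alpha=\varepsilon\quad\text{in }E(C^*_{n_0},\mathbb C).\tag{3.6}$$
We fix the inner product on $\eta=(\mathcal E,D)$ as in Subsection 2.B, with $\|g\|\le e^{n_0|g|}$.

Let $\Delta\colon C^*_{n+n_0}\to C^*_{n_0}\otimes_{\max}C^*_n$ send $g$ to $g\otimes g$. The surjection in (b) is $(\varepsilon\otimes1)\circ\Delta$. By (3.6) its class is
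$$\Delta\cdot(j(\eta)\otimes1)\cdot(\alpha\otimes1).\tag{3.7}$$

We now make $\tau=\tau_n$ unitary over $U$. With a cutoff function $\chi_U$ on $U$, put
$$h_\theta(u)=1-\theta+\theta\sum_{k\in G}\chi_U(k^{-1}u)\,\tau(k^{-1})^*\tau(k^{-1}),$$
$$v_g(u,\theta)=h_\theta(u)^{1/2}\,\tau(g)\,h_\theta(g^{-1}u)^{-1/2}.$$
We have $\tau(g)^*h_1(u)\tau(g)=h_1(g^{-1}u)$. So $v_g$ is a cocycle in $C_b(U\times[0,1],C^*_n)$ with $\|v_g\|\le e^{n|g|}$. It equals $\tau(g)$ at $\theta=0$ and is unitary at $\theta=1$.

The cocycle acts on $\mathcal E\otimes C^*_n[0,1]$ and commutes with $D\otimes1$. Twisting the action by it and applying descent gives a homotopy of Kasparov modules for $C^*_{n+n_0}$. The homotopy starts at $\Delta\cdot(j(\eta)\otimes1)$. It ends at the pullback of $j(\eta)\cdot\delta$, where
$$\delta\colon A\rtimes G\to(A\rtimes G)\otimes C^*_n,\qquad ag\mapsto a\,v_g(\cdot,1)\,g.$$

Thus (3.7) factors through $x=\delta\cdot(\alpha\otimes1)\in KK^G(A,C^*_n)$. This is $\alpha$ twisted by the pullback of $[\tau_n]$ along a classifying map $U\to Z$. The two maps $Z\times U\to Z$ are equivariantly homotopic, so $p^*x=p^*\alpha\cdot[\tau_n]$. By (D1) and (D2) we can write $\alpha=\alpha'\cdot\mathsf D$, and then $x=\alpha'\cdot\mu_n$. ∎

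## 4. The de Rham complex of step functions

### 4.A. Forms and the contraction

A *cell* is a tuple $\sigma=(g_0,\dots,g_m)$ of elements of $G$. Put
$$d_i=1+|g_{i-1}^{-1}g_i|,\qquad L(\sigma)=\sum_{i=1}^md_i,\qquad \Delta_m=\{0\le s_1\le\dots\le s_m\}\subset\mathbb R^m.$$
The pair $(\sigma,s)$ represents the step function on $[0,\infty)$ that jumps from $g_{i-1}$ to $g_i$ at time $s_i$. We will often use
$$\sum_{g\in G}e^{-1-|g|}\le2/e<1.\tag{4.1}$$

A *form on $Y$* is a family of smooth forms $\omega_\sigma$ on $\Delta_m$ satisfying two conditions.

* For $0\le i<m$, with $s_0=0$, the restriction of $\omega_\sigma$ to $s_i=s_{i+1}$ is the form on the cell obtained by omitting $g_i$.
* On $s_m\ge1$, the form $\omega_\sigma$ is the pullback of $\omega_{(g_0,\dots,g_{m-1})}$.

Forms are therefore determined on the disjoint union $Y$ of the compact simplices $\{\sigma\}\times\{s\in\Delta_m:s_m\le1\}$. The group acts by left translation of cells. On each cell let $X=\sum_i\partial_i$.

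Let $\varphi_a(s)=(a,s_1+a,\dots,s_m+a)$, and define
$$(H\omega)_\sigma=-\int_0^1\varphi_a^*\,\iota_X\omega_{(1,g_0,\dots,g_m)}\,da.$$
This is again a form on $Y$, because $\varphi_a$ maps the faces in the first condition to faces tangent to $X$, and preserves the region in the second. Cartan's formula gives
$$[d,H]=1-\Pi,\tag{4.2}$$
where $\Pi\omega$ is the constant function with value $\omega_{(1)}$.

### 4.B. The Hilbert space

On $Y$ put
$$\ell=1+|g_0|+\sum_ie^{-s_i}d_i,\qquad \lambda(\ell)=\ell\,(1+\log\ell)^{-1/4}.$$
Then $m\le L\le e\ell$. The function $\lambda$ is increasing, and $\lambda(\ell)/\ell$ decreases to $0$.

Give each cell the flat metric in which the $\partial_i/d_i$ are orthonormal. Let $\nabla^j\omega$ be the tuple of all $j$-fold derivatives of the coefficients of $\omega$ with respect to the operators $e^{s_i}\partial_i$. Using Euclidean norms, put
$$|\omega|_j^2=|\nabla^j\omega|^2+|\nabla^j\iota_X\omega|^2.$$

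Fix integers $0=N_0<N_1<\cdots$, to be chosen in Lemma 5.2. Set
$$w_j(\ell)=(\ell+N_j)^{N_j},\qquad W_{j,k}=w_j(\ell)\,\lambda(\ell)^k\,e^{8\ell+|g_0|}.$$
Note that $w_j(\ell+r)\le e^rw_j(\ell)$ for $r\ge0$. For a form of degree $k$ define
$$\|\omega\|^2=\sum_{j\ge0}\int_Y|\omega|_j^2\;W_{j,k}^{-2}\;\ell^m\,ds.$$
Different degrees are declared orthogonal. By the Sobolev embedding on each simplex, the forms of finite norm constitute a separable Hilbert space $E$. It is graded by the parity of the degree, and $d$ is a closed operator on it.

**Proposition 4.3.** *The constants belong to $E$, and $\Pi$ is bounded. The group acts on $E$ with $\|g\|\le e^{15|g|}$. The operator $H$ is compact.*

*Proof.* A simplex has volume $1/m!$, and $\ell^m/m!\le e^\ell$. Hence its contribution to $\|1\|^2$ is at most $e^{-|g_0|-L}$, which is summable by (4.1). The operator $\Pi$ is bounded because the cell $(1)$ is an atom.

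Translation by $g$ changes $\ell$ and $|g_0|$ by at most $|g|$. As $k\le m\le e\ell$, it changes each of $\lambda^k$ and $\ell^m$ by a factor of at most $e^{e|g|}$. This gives $\|g\|\le e^{(10+3e/2)|g|}\le e^{15|g|}$.

To estimate $H$, fix $y=(\sigma,s)$ and $a\in[0,1]$. Let $y_a\in Y$ be obtained from $((1,\sigma),\varphi_as)$ by dropping the jumps after time $1$. Write $\ell=\ell(y)$, $\ell'=\ell(y_a)$ and $\delta=\ell-\ell'+1$. A direct computation gives
$$\delta=(1-e^{-a})\ell+e^{-a}\sum_{\text{dropped}}e^{-s_i}d_i.$$
Consequently
$$\delta\ge\frac{a\ell}2,\qquad \delta\ge\frac1e\sum_{\text{dropped}}d_i.\tag{4.4}$$

The map $\varphi_a$ is an isometric embedding, and each derivative $e^{s_i}\partial_i$ of a pullback gains a factor $e^{-a}$. If $\partial_0$ is the new coordinate vector, then $|\partial_0|=1+|g_0|$ and
$$\iota_X\varphi_a^*\iota_X=-\varphi_a^*\iota_{\partial_0}\iota_X.$$
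It follows that
$$|H\omega|_j(y)\le(2+|g_0|)\int_0^1e^{-aj}|\omega|_j(y_a)\,da.$$

Let $\omega$ have degree $k+1$, and put $f_j=|\omega|_j/W_{j,k+1}$. The first vertex of $y_a$ is $1$, and we have $\ell'\le\ell+1$ and $k\le e\ell$. Therefore
$$\frac{|H\omega|_j}{W_{j,k}}(y)\lesssim\lambda(\ell)\int_0^1e^{-aj-8\delta}f_j(y_a)\,da.\tag{4.5}$$

We apply Schur's test to the right side, with the measure $\ell^m ds$. By (4.4) the row integral at $y$ is at most $\lambda(\ell)/(4\ell+j)$.

For the column integral, fix $y_a$, with $p+1$ jumps. This determines $a$ and the first $p$ jumps of $y$, with Jacobian $1$. The other $r\ge0$ jumps of $y$ have arbitrary labels, and their times range over a simplex of volume $a^r/r!$. Since $p+1\le e\ell'$ and $a\ell\le2\delta$, we have
$$(\ell/\ell')^{p+1}\le e^{3\delta},\qquad (a\ell)^r/r!\le e^{2\delta}.$$
Using $\lambda(\ell)\le\ell$, then (4.4) and (4.1), we bound the column integral by
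$$\sum_r\sum_{\text{labels}}\int(\ell/\ell')^{p+1}\ell^re^{-8\delta}\;\le\;\sum_r\sum_{\text{labels}}\;\prod_{\text{dropped}}e^{-d_i}\;\le\;\sum_r(2/e)^r<4.$$

Thus $H$ is bounded. Moreover, the part of the norm of $H\omega$ coming from $\ell+j\ge N$ tends to zero as $N\to\infty$, uniformly for $\|\omega\|\le1$. The remaining part involves finitely many derivatives on finitely many simplices. On these simplices $H\omega$ is bounded in every Sobolev norm, so Rellich's theorem proves compactness. ∎

## 5. Construction of the transfer

We use the following map, which is constructed in Section 6. The symbols $\|\cdot\|_1$ and $\|\cdot\|_2$ denote the trace norm and the Hilbert–Schmidt norm.

**Theorem 5.1 ($Y$ to $\mathbb S$).** *There is an equivariant smooth function $\xi$ on $Y$, in the sense of Subsection 4.A, with values in $\mathbb S$, such that*
$$\|d\xi\|_1+\|X\xi\|\lesssim\lambda(\ell).$$
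*For each $j$, its partial derivatives of order $j$ are bounded by a polynomial in $\ell$.*

### 5.A. Multipliers

**Lemma 5.2.** *Let $\mathcal C$ be a set of smooth $\mathcal L(\mathcal E)$-valued maps defined near $\mathbb S$. Assume that their derivatives of each order, including order zero, are uniformly bounded on $\mathbb S$. Then the $N_j$ can be chosen so that, for $c\in\mathcal C$ and $f=c\circ\xi$, multiplication by $f$ and by $df$ defines uniformly bounded adjointable operators on $E\otimes\mathcal E$. If $c$ has compact values and $T$ is compact on $E$, then $fT$ and $(df)T$ are compact.*

*Proof.* The definition of the norm embeds $E$ in a sum $\widehat E$ of $L^2$-spaces indexed by $j$. The Leibniz rules for $\nabla$ and $\iota_X$ extend both multiplications to pointwise operators on $\widehat E\otimes\mathcal E$ that are triangular in $j$.

Write $d\xi=\sum_ra_r\,h_r\otimes\theta_r$ in singular value decomposition. Then $df=\sum_ra_r\,c'(\xi)(h_r)\,\theta_r$. Exterior multiplication by a unit covector has norm $1$, so exterior multiplication by $df$ has norm at most $\|c'\|\,\|d\xi\|_1$. Raising the degree contributes a factor $\lambda^{-1}$ to the weight. By Theorem 5.1, the diagonal entries are uniformly bounded.

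For $1\le i\le j$, the entry from $j-i$ to $j$ has norm at most $2^jM_i(\ell)w_{j-i}(\ell)/w_j(\ell)$, where $M_i$ is a polynomial. Here we use Theorem 5.1 and $m\le e\ell$. Choose $N_j$ inductively so that these bounds are at most $2^{-j}$. The norms of all off-diagonal entries are then summable.

The operators preserve the complemented submodule $E\otimes\mathcal E$. Indeed, applying a bounded functional on $\mathcal E$ to the image of $\omega\otimes x$ gives a form on $Y$ of finite norm.

Finally, suppose $c$ has compact values. For $\omega\in E$, our pointwise estimates show that $x\mapsto f\omega x$ and $x\mapsto(df)\omega x$ are given by Bochner square-integrable functions with values in compact operators. They are therefore compact. Approximating $T$ by operators of finite rank proves the last assertion. ∎

### 5.B. The Fredholm operator

For $\kappa>0$ let $E^1$ be the domain of $d$, with squared norm $\|\omega\|^2+\kappa^2\|d\omega\|^2$. Then $d$ is bounded and equivariant on $E^1$, and again $\|g\|\le e^{15|g|}$.

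We regard $E^1\otimes\mathcal E$ as a complemented submodule of $(E\oplus E)\otimes\mathcal E$. Let $T$ be a homogeneous operator built from $H$, $\Pi$, group elements and the multipliers above. It acts on this submodule as the restriction of
$$\begin{pmatrix}T&0\\ \kappa[d,T]&\pm T\end{pmatrix}.$$
Hence the essential norms satisfy
$$\|T\|_{\mathrm{ess},\,E^1\otimes\mathcal E}\le\|T\|_{\mathrm{ess},\,E\otimes\mathcal E}+\kappa\,\|[d,T]\|_{\mathrm{ess},\,E\otimes\mathcal E}.\tag{5.3}$$

Let $c$ be tame, and write $c$ also for multiplication by $c\circ\xi$. On the graded tensor product $E^1\otimes\mathcal E$ put
$$K=(1-c^2)H,\qquad D=\kappa d+\kappa^{-1}K+c.\tag{5.4}$$

**Lemma 5.5.** *For small $\kappa$, the pair $(E^1\otimes\mathcal E,D)$ is a Fredholm representation.*

*Proof.* Write $\equiv$ for equality modulo compact operators on $E\otimes\mathcal E$. Proposition 4.3 and Lemma 5.2 give $K\equiv0$ and
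$$[d,K]=(1-c^2)(1-\Pi)-d(c^2)H\equiv1-c^2.$$
Thus $D^2=1+\kappa\,dc+T$, where
$$T=-(1-c^2)\Pi-d(c^2)H+\kappa^{-2}K^2+\kappa^{-1}[K,c].$$
We have $T\equiv0$ and $[d,T]\equiv d(c^2)$. By (5.3), the essential norm of $D^2-1$ on $E^1\otimes\mathcal E$ is at most $\kappa(\|dc\|+\|d(c^2)\|)$. This is less than $1$ for small $\kappa$.

Since $d$ and $c$ are equivariant, $gDg^{-1}-D=\kappa^{-1}(gKg^{-1}-K)$. This operator and its commutator with $d$ are compact on $E\otimes\mathcal E$. By (5.3) it is compact on $E^1\otimes\mathcal E$. ∎

*Proof of Theorem 3.2.* For $v\in\mathbb S$ and $\theta\in[0,1]$, put
$$c_{v,\theta}(\xi)=c((1-\theta)\xi+\theta v).$$
For $\xi\in\mathbb S$ the argument has norm at least $1/\sqrt2$. Apply Lemma 5.2 to the maps $c_{v,\theta}$, the maps $1-c_{v,\theta}^2$, and their difference quotients in $(v,\theta)$. The resulting multipliers depend norm-continuously on $(v,\theta)$. Fix $\kappa$ so that the estimate in Lemma 5.5 applies to all of them. Define $\operatorname{tr}(c)$ by (5.4).

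We first analyze (5.4) when the multiplier $c$ is constant on $Y$. Put
$$H'=(1-\Pi)H(1-\Pi),\qquad H_1=H'dH'=H'-H'^2d.$$
Then $[d,H_1]=1-\Pi$ and $H_1^2=0$. By (5.3), the operators $H'^2$ and $gHg^{-1}-H$ are compact on $E^1$. So $H_1$ is a compact perturbation of $H$ on $E^1$, and we may replace $H$ by $H_1$ in (5.4).

In the decomposition
$$E^1=\mathbb C\oplus dE^1\oplus H_1E^1,$$
the first two summands are invariant. The projection $H_1d$ onto the third commutes with $G$ modulo compact operators. Hence the component of each $g$ from the third summand to the first two is compact.

Multiply this component by a scalar running from $1$ to $0$. We obtain a norm-continuous path of representations with a common exponential bound. All of them commute with $d$, and with $H_1$ modulo compact operators. At the end of the path, $H_1$ and $\Pi$ are equivariant. The operator $D$ equals $c$ on $\mathbb C\otimes\mathcal E$. On the complementary summand its square is $(1-c^2)+c^2=1$, so that summand contributes zero. This proves (b).

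For (a), apply (5.4) to $c_{\zeta(z),\theta}$. These multipliers are equivariant jointly in $z$ and $y$. The proof of Lemma 5.5 therefore gives a deformation of families over $Z$ in the sense of Subsection 2.A. At $\theta=0$ it is the constant family $\operatorname{tr}(c)$. At $\theta=1$ the multiplier is $c(\zeta(z))$, which is constant on $Y$. The deformation just described then reduces the family to $c\circ\zeta$. ∎

## 6. Mapping $Y$ to the sphere

It remains to prove Theorem 5.1. Fix a smooth function $\vartheta\colon\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$.

### 6.A. Averages of distance functions

Let $\mathcal P=|\cdot|+\ell^\infty(G,\mathbb R)$. This affine space carries the translation action of $G$ and contains the functions $\rho_g(x)=|g^{-1}x|$. As in Besson–Courtois–Gallot [BCG], consider
$$q\colon\mathcal P\to\mathbb S,\qquad q(\rho)=e^{-\rho}/\|e^{-\rho}\|.$$
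Its derivative in a direction $f$ has norm at most $\|f\|_\infty$. The derivative of the logarithm of each coordinate has absolute value at most $2\|f\|_\infty$.

For a cell $\sigma$ put $f_i=\rho_{g_i}-\rho_{g_{i-1}}$, so that $\|f_i\|_\infty\le d_i$. For an integer $R\ge1$ let $\mathcal P_R$ consist of all functions
$$\rho=\rho_{g_0}+\sum_ia_if_i,\qquad 1\ge a_1\ge\dots\ge a_m\ge0,\qquad L(\sigma)\le R.$$
Such a function satisfies $q(\rho)(g_0)\ge e^{-2R}/2$. The next lemma is an instance of Maurey's empirical method [Pi].

**Lemma 6.1.** *There is a finite set $\mathcal N\subset\mathbb S$ with $\log|\mathcal N|\lesssim R$ such that, for every $\rho\in\mathcal P_R$ as above, some $x\in\mathcal N$ satisfies $\|q(\rho)-g_0x\|^2\lesssim1/R$.*

*Proof.* We may assume $g_0=1$. Round each $a_i$ independently to one of its two neighbors in $(Rd_i)^{-1}\mathbb Z$, preserving its expectation. The resulting change $f$ of $\rho$ is a sum of at most $R$ independent centered terms, each bounded by $1/R$. So $\|f\|_\infty\le1$ and $\mathbb Ef(g)^2\le1/R$ for every $g$. Since
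$$\|q(\rho+f)-q(\rho)\|\le2\|q(\rho)(e^{-f}-1)\|\le2e\,\|q(\rho)f\|,$$
some rounding has squared error at most $4e^2/R$.

Let $\mathcal N$ be the image under $q$ of all possible roundings. By (4.1) there are at most $4e^R$ cells with $g_0=1$ and $L\le R$. For each, there are at most $4^R$ monotone sequences $(\lfloor Ra_i\rfloor)_i$. Given this sequence, there are at most $\prod(d_i+1)\le2^R$ roundings. ∎

### 6.B. Reducing the trace norm

**Proposition 6.2.** *For all large $R$ there is an equivariant smooth map $v_R\colon\mathcal P\to V$, with non-negative values of norm at most $1$, that has the following properties.*

*(a) On $\mathcal P_R$ we have $\|v_R-q\|\le1/8$.*

*(b) For every linear map $T\colon\mathbb R^m\to\ell^\infty(G,\mathbb R)$ with $\|Te_i\|_\infty\le1$ for all $i$, we have at every point*
$$\|dv_R\circ T\|_1\lesssim\sqrt{mR/\log R}.$$

*(c) Each derivative of $v_R$ is bounded by a polynomial in $R$.*

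The proof averages a regularized projection onto $G\mathcal N$ over many scales. The integral identity (6.3) is a deterministic analog of the relation between information and mean square error in [GSV].

*Proof.* For $i=(g,x)\in G\times\mathcal N$ put $x_i=gx$ and $\pi_i(\rho)=q(\rho)(g)^2/|\mathcal N|$. These weights have sum $1$, and $|d\log\pi_i(f)|\le4\|f\|_\infty$. The function
$$\Phi(\rho,w)=\log\sum_i\pi_i(\rho)\,e^{\langle w,x_i\rangle}$$
is smooth, and convex in $w\in V$. It is a difference of cumulant generating functions of bounded random variables. Hence its derivatives of each positive order are bounded independently of $R$.

Write $q=q(\rho)$. For $t>0$ let $u=u(\rho,t)$ be the unique minimizer in
$$F(\rho,t)=\frac{3t}2-\min_{u\in V}\Big(\frac t2\|u\|^2+\Phi\big(\rho,t(2q-u)\big)\Big).$$
The equation for the minimizer is
$$u=\sum_ip_ix_i,\qquad p_i=\frac{\pi_i\,e^{t\langle2q-u,x_i\rangle}}{\sum_l\pi_l\,e^{t\langle2q-u,x_l\rangle}}.$$
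In particular, $u$ is equivariant, non-negative and of norm at most $1$.

Let $\Sigma$ be the covariance operator of the $x_i$ for the weights $p_i$. It is positive and has trace $1-\|u\|^2$. Since $\|(1+t\Sigma)^{-1}\|\le1$, the implicit function theorem shows that $u$ is smooth, with derivatives in $\rho$ bounded polynomially in $t$. Its first derivative in $\rho$ is given by
$$(1+t\Sigma)\,du=2t\Sigma\,dq+\sum_ip_i\,(x_i-u)\,d\log\pi_i.$$
We have
$$\|t\Sigma(1+t\Sigma)^{-1}\|_2^2\le t\operatorname{tr}\Sigma,\qquad \|dq\circ T\|_2\le\sqrt m,\qquad \sum_ip_i\|x_i-u\|\le1.$$
Therefore
$$\|du\circ T\|_1\le\sqrt m\,\Big(2\sqrt{t(1-\|u\|^2)}+4\Big).\tag{$*$}$$

Differentiating at the minimizer gives $\partial_tF=\|q-u\|^2+\frac12(1-\|u\|^2)$. As $F\to0$ for $t\to0$, we obtain
$$F(\rho,t_1)=\int_0^{t_1}\Big(\|q-u\|^2+\tfrac12(1-\|u\|^2)\Big)\,dt.\tag{6.3}$$
In the same way, $|d_\rho F(f)|\le(4+2t)\|f\|_\infty$. Keeping a single term of the sum that defines $\Phi$ yields
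$$F(\rho,t)\le t\|q-x_i\|^2-\log\pi_i\qquad\text{for every }i.$$

Take $t_1=R^{5/4}$ and put $F_1(\rho)=F(\rho,t_1)$. By the last inequality and Lemma 6.1, there is an absolute constant $C_1$ with $F_1\le C_1R$ on $\mathcal P_R$. Define
$$\bar u=\frac4{\log R}\int_R^{t_1}u\,\frac{dt}t,\qquad v_R=\vartheta\Big(\frac{F_1}{C_1R}\Big)\,\bar u.$$
The Cauchy–Schwarz inequality, together with (6.3) and $(*)$, gives
$$\|\bar u-q\|^2\le\frac{4F_1}{R\log R},\qquad \|d\bar u\circ T\|_1\lesssim\sqrt m\,\Big(\sqrt{\frac{F_1}{\log R}}+1\Big).$$

The first estimate proves (a). On the support of the cutoff we have $F_1\le2C_1R$. The derivative of the cutoff adds an operator of rank one and norm $\lesssim R^{1/4}\sqrt m$. This proves (b). Assertion (c) follows from the polynomial bounds for $u$. ∎

### 6.C. Averaging along the flow

*Proof of Theorem 5.1.* Fix a smooth non-increasing function $\psi$ that equals $1$ on $(-\infty,0]$ and $0$ on $[\frac12,\infty)$. For $a\in[0,\frac12]$ put
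$$\rho^a(\sigma,s)=\rho_{g_0}+\sum_i\psi(s_i-a)f_i.$$
This is an equivariant function satisfying both conditions of Subsection 4.A. Moreover $X\rho^a=-\partial_a\rho^a$, and $\rho^a\in\mathcal P_R$ whenever $L\le R$.

Fix a smooth probability density $\phi$ supported in $(0,\frac12)$. For large $R$ put $\epsilon=(\log R)^{-1/4}$ and $N=\epsilon^2R$, and define
$$\xi_R=\frac{C_2}\epsilon\int N\phi(Na)\,v_R(\rho^a)\,da.$$
The absolute constant $C_2$ is chosen below. The derivative of $\rho^a$ sends each orthonormal vector $\partial_i/d_i$ to a function bounded by $\|\psi'\|_\infty$. Proposition 6.2(b) and integration by parts in $a$ give, on every cell,
$$\|d\xi_R\|_1\lesssim\epsilon\sqrt{mR},\qquad \|X\xi_R\|\lesssim N/\epsilon=\epsilon R.\tag{6.4}$$

Suppose $L\le R$. Then $\|\rho^a-\rho^{a'}\|_\infty\lesssim R|a-a'|$. By Proposition 6.2(a), we can divide $[0,1/(2N)]$ into $\lesssim\epsilon^{-2}$ intervals such that
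$$\langle v_R(\rho^a),v_R(\rho^{a'})\rangle\ge\tfrac12$$
whenever $a$ and $a'$ lie in the same interval. All other such inner products are non-negative. By the Cauchy–Schwarz inequality, the integral defining $\xi_R$ has norm $\gtrsim\epsilon$. We choose $C_2$ so that
$$\|\xi_R\|\ge1\qquad\text{if }L\le R.\tag{6.5}$$

It remains to combine the scales. Fix $j_0$ so that the construction applies to $R=2^j$ for all $j\ge j_0$. Put
$$\eta_j=\frac{\xi_{2^j}}{\sqrt{1+\|\xi_{2^j}\|^2}},\qquad \tilde\xi=\sum_{j\ge j_0}\eta_j\prod_{j_0\le i<j}\vartheta\big(4\|\eta_i\|^2\big).$$
The $\eta_j$ are non-negative, have norm at most $1$, and satisfy the estimates (6.4).

On a given cell, let $J\ge j_0$ be minimal with $L\le2^J$. By (6.5) we have $\|\eta_J\|^2\ge1/2$ on this cell, so all terms with $j>J$ vanish there. At each point, the first $\eta_j$ of norm at least $1/2$ has coefficient $1$. All terms are non-negative, so $\|\tilde\xi\|\ge1/2$.

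Set $\xi=\tilde\xi/\|\tilde\xi\|$. This is an equivariant smooth function on $Y$ with values in $\mathbb S$. The derivative of $\eta_j$ occurs in at most $J-j+1$ terms. Using $m\le2^J$, we conclude that
$$\|d\xi\|_1+\|X\xi\|\;\lesssim\;\sum_{j=j_0}^J(J-j+1)\,j^{-1/4}\,2^{(j+J)/2}\;\lesssim\;2^JJ^{-1/4}\;\lesssim\;\lambda(\ell).$$
Only scales $R\lesssim\ell$ occur on the cell. Hence Proposition 6.2(c) gives the polynomial bounds for the higher derivatives. ∎

This completes the proof of Theorem 3.2, and with it the proofs of Theorems 1.1 and 1.3.

## References

[BCG] G. Besson, G. Courtois, S. Gallot, *Volume et entropie minimale des espaces localement symétriques*, Invent. Math. 103 (1991).

[BGW] P. Baum, E. Guentner, R. Willett, *Expanders, exact crossed products, and the Baum–Connes conjecture*, Ann. K-Theory 1 (2016).

[BL] A. Bartels, W. Lück, *Algebraic K-theory of reductive p-adic groups*, arXiv:2306.03452.

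[GHT] E. Guentner, N. Higson, J. Trout, *Equivariant E-theory for C\*-algebras*, Mem. Amer. Math. Soc. 148 (2000).

[GSV] D. Guo, S. Shamai, S. Verdú, *Mutual information and minimum mean-square error in Gaussian channels*, IEEE Trans. Inform. Theory 51 (2005).

[HK] N. Higson, G. Kasparov, *E-theory and KK-theory for groups which act properly and isometrically on Hilbert space*, Invent. Math. 144 (2001).

[HKT] N. Higson, G. Kasparov, J. Trout, *A Bott periodicity theorem for infinite dimensional Euclidean space*, Adv. Math. 135 (1998).

[Ka] G. Kasparov, *Equivariant KK-theory and the Novikov conjecture*, Invent. Math. 91 (1988).

[KS] G. Kasparov, G. Skandalis, *Groups acting properly on "bolic" spaces and the Novikov conjecture*, Ann. of Math. 158 (2003).

[La1] V. Lafforgue, *K-théorie bivariante pour les algèbres de Banach et conjecture de Baum–Connes*, Invent. Math. 149 (2002).

[La2] V. Lafforgue, *La conjecture de Baum–Connes à coefficients pour les groupes hyperboliques*, J. Noncommut. Geom. 6 (2012).

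[Mi] A. S. Mishchenko, *Infinite-dimensional representations of discrete groups, and higher signatures*, Izv. Akad. Nauk SSSR Ser. Mat. 38 (1974).

[MN] R. Meyer, R. Nest, *The Baum–Connes conjecture via localisation of categories*, Topology 45 (2006).

[Ni] S. Nishikawa, *On the lifting of the Dirac elements in the Higson–Kasparov theorem*, arXiv:1608.06375.

[O1] OpenAI, *A torsion-free counterexample to reduced Baum–Connes injectivity*, preprint (2026), github.com/openai/math.

[O2] OpenAI, *An irrational-trace counterexample to reduced Baum–Connes*, preprint (2026), github.com/openai/math.

[Pi] G. Pisier, *Remarques sur un résultat non publié de B. Maurey*, Séminaire d'Analyse Fonctionnelle 1980–1981, École Polytechnique.

[Tu] J.-L. Tu, *The gamma element for groups which admit a uniform embedding into Hilbert space*, Oper. Theory Adv. Appl. 153 (2005).
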